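\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{counter}{Counter-example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\osc}{osc}
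\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{\bf Generalized principal eigenvalues in random media, approximate
correctors and homogenization without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture $\lambda_1'=\lambda_1''$ of Berestycki and Rossi for
linear elliptic operators with stationary ergodic coefficients, in the whole
space and in a class of random domains. For Hamilton-Jacobi equations, viscous or
not and convex or not, we show that the analogous identity is equivalent to almost
sure homogenization, and also to the existence of stationary approximate
correctors. We then establish this identity for every coercive equation with
Lipschitz estimates whose law is rotation invariant. These equations therefore
homogenize, in any dimension, with no convexity or mixing assumption. In dimension
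one no symmetry is needed.
\end{abstract}

{\em MSC 2020:} Primary 35B27; Secondary 35B50, 35F21, 35J15, 60K37.

{\em Keywords:} Principal eigenvalue, maximum principle, random media, correctors,
stochastic homogenization, non-convex Hamiltonians.

\tableofcontents

\section{Definitions and main results}

\subsection{Introduction}

Does an elliptic operator in a random medium have a well defined principal
eigenvalue? What replaces the periodic principal eigenfunction? And what remains of
these objects when the equation is nonlinear?

For an operator
\[
Lu=a_{ij}(x)\partial_{ij}u+b_i(x)\partial_iu+c(x)u
\]
in an unbounded domain $\Om\subset\R^N$, H.~Berestycki and L.~Rossi \cite{BR},
building on \cite{BNV,BHR}, studied the two numbers
\begin{align*}
\lambda_1'&:=\inf\{\lambda:\ \exists\,\phi>0,\ \sup\phi<\infty,\
 \phi=0\text{ on }\partial\Om,\ (L+\lambda)\phi\geq0\},\\
\lambda_1''&:=\sup\{\lambda:\ \exists\,\phi,\ \inf\phi>0,\ (L+\lambda)\phi\leq0\},
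\end{align*}
where $\phi\in W^{2,N}_{\rm loc}(\Om)$. For bounded coefficients, they showed that
the maximum principle holds if $\lambda_1''>0$ and fails if $\lambda_1'<0$. They
conjectured that $\lambda_1'=\lambda_1''$, so that a single number would govern it.
This is true in periodic media \cite{BR} and for almost periodic operators
(see \cite{BN2,Ro}). P.~Maillard and O.~Tough \cite{MT} proved it for self-adjoint
operators and disproved it in general.

We first prove the conjecture in stationary ergodic media. We then observe that,
after the substitution $\phi=e^{-u}$, both definitions make sense for an arbitrary
Hamilton-Jacobi operator. They turn out to give exactly the upper and the lower
limit in the homogenization problem
\begin{equation}\label{HJ}
\partial_tu^\e-\e\Tr\big(A(\tfrac x\e,\om)D^2u^\e\big)
+H\big(Du^\e,\tfrac x\e,\om\big)=0,\qquad t>0,\ x\in\R^N.
\end{equation}
The nonlinear form of the conjecture is thus equivalent to homogenization. Our main
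result, Theorem \ref{thm:main}, is that it holds whenever the law of the medium is
isotropic, whatever the shape of $H$.

\subsection{Motivations: correctors and non-convex homogenization}

In a periodic medium, homogenization rests on the corrector, which in the linear
case is minus the logarithm of the periodic principal eigenfunction. In an almost
periodic medium, H.~Ishii \cite{Is} replaced it with approximate correctors, which
solve the cell problem up to a uniformly small error. In a random medium exact
correctors may not exist \cite{LS03}. P.~Cardaliaguet and P.~E.~Souganidis
\cite{CS} constructed them, on an enlarged probability space, for certain extremal
slopes. Approximate correctors were obtained by A.~Davini and A.~Siconolfi
\cite{DS1} for first order equations with convex sublevel sets in dimension one;
the case of higher dimension was left open (see also \cite{DS2}). For linear
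operators on the line, the related identity between generalized principal
eigenvalues is due to H.~Berestycki and G.~Nadin \cite{BN1}.

For $H$ convex in the gradient, homogenization of \eqref{HJ} was proved without
correctors, by subadditivity or by duality \cite{So,RT,LS05,KRV,AS}. For first
order equations, convex sublevel sets suffice \cite{AS2}. Without convexity,
homogenization can fail when $N\geq2$. This was discovered by B.~Ziliotto
\cite{Zi}; see \cite{FS} for general saddle points and \cite{FFZ} for viscous
equations. The positive results closest to ours are of four kinds.
\begin{itemize}
\item For $N=1$: first order equations \cite{ATY2,Ga1}, and viscous equations
under further conditions on the medium \cite{DKY}, with non-degenerate diffusion
\cite{Da1}, or with convex sublevel sets \cite{Da2}.
\item First order Hamiltonians assembled from quasiconvex and quasiconcave pieces
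\cite{ATY1,QTY,Ga2}.
\item Media with a finite range of dependence, when $H$ is positively homogeneous
\cite{AC} or has star-shaped sublevel sets \cite{FS}.
\item Isotropic media: a partial result in \cite{Fe}, and homogenization in
probability under a homogeneity condition on $H$ in \cite{CS}.
\end{itemize}

\subsection{Hypotheses and definitions}\label{sec:hyp}

Let $(\cE,\PP)$ be a complete probability space with a jointly measurable, measure
preserving, ergodic action $(T_x)_{x\in\R^N}$. A measurable function is
{\em stationary} if $f(x+y,\om)=f(x,T_y\om)$. No integrability is required. We
usually omit $\om$, and we write $\jp x:=\sqrt{1+|x|^2}$.

\medskip\noindent{\bf The linear setting.}
The coefficients of $L$ are stationary, bounded and uniformly elliptic, and the
$a_{ij}$ are continuous in $x$. The domain is connected and satisfies
$\Om(T_y\om)=\Om(\om)-y$. It is either $\R^N$ or uniformly of class $C^{2,1}$. The
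constants in these bounds are deterministic. Let $d_\Om$ be the geodesic distance
in $\Om$, and $\Om^r:=\{x\in\Om:\dist(x,\partial\Om)>r\}$. We assume that, for some
constant $\kappa$, almost surely
\begin{equation}\label{geo}
\sup_{x,y\in\Om\cap B_R}\big(d_\Om(x,y)-\kappa|x-y|\big)=o(R)
\quad\text{as }R\to\infty.
\end{equation}
This is trivial for $\Om=\R^N$. By the chemical distance estimate of \cite{AP}, it
also holds for a smooth tubular neighborhood of the infinite cluster of
supercritical Bernoulli percolation, shifted by a uniform point of the unit cube.

\medskip\noindent{\bf The nonlinear setting.}
Here $\cE$ is a compact metric space, the action is continuous, and
\[
A(x,\om)=(\sigma\sigma^T)(T_x\om),\qquad H(q,x,\om)=H(q,T_x\om).
\]
The functions $\sigma$ and $H$ are continuous, and $x\mapsto\sigma(T_x\om)$ is
Lipschitz uniformly in $\om$. Stationary coefficients which are bounded and
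uniformly continuous for bounded $q$, uniformly in $\om$, can always be put in this
form: take for $\cE$ the closure of the set of their realizations. The matrix $A$
may degenerate or vanish. For $p\in\R^N$ we set
\[
F_p[w]:=-\Tr\big(A(x)D^2w\big)+H(p+Dw,x),\qquad F:=F_0.
\]
Equations and inequalities involving $F_p$ are meant in the viscosity sense. We
always assume the usual Lipschitz estimates:
\begin{itemize}
\item[(L)] For every $R>0$ there is $\ell\geq1$ such that, for all $\om\in\cE$,
$|p|\leq R$, $\delta\in(0,1]$ and all $1$-Lipschitz $f$ with $|f|\leq R$, the
equation $\delta v+F_p[v]=f$ has a bounded $\ell$-Lipschitz solution in $\R^N$.
Moreover, the problem $\partial_tu+F_p[u]=0$, $u(0,\cdot)=0$, has a continuous
solution which is bounded for bounded $t$ and $\ell$-Lipschitz in $x$.
\end{itemize}
We call $v_p^\delta$ the first solution when $f=0$, and $u_p$ the second one.

We say that $H$ is {\em coercive} if $\inf_\om H(q,\om)\to+\infty$ as
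$|q|\to\infty$. Condition (L) is classical if $A=0$ and $H$ is coercive. For general
$A$, it follows from Bernstein's method (see \cite[Section 3]{AT} and \cite{DK}) if,
for some $m>1$ and $C>0$,
\begin{equation}\label{struct}
\begin{gathered}
C^{-1}|q|^m-C\leq H\leq C(1+|q|^m),\\
|D_qH|\leq C(1+|q|^{m-1}),\qquad |D_xH|\leq C(1+|q|^m).
\end{gathered}
\end{equation}

\begin{definition}\label{def:H}
For $p\in\R^N$ and $\om\in\cE$, we set
\begin{align*}
H^+(p)&:=\inf\{\mu:\ \exists\,w\text{ Lipschitz},\ \sup w<+\infty,\
 F_p[w]\leq\mu\text{ in }\R^N\},\\
H^-(p)&:=\sup\{\mu:\ \exists\,w\text{ Lipschitz},\ \inf w>-\infty,\
 F_p[w]\geq\mu\text{ in }\R^N\}.
\end{align*}
\end{definition}

If $F[w]=e^wL(e^{-w})$ then, up to the regularity asked of the test functions,
$H^+(0)$ is $-\lambda_1''$ and $H^-(0)$ is $-\lambda_1'$.

The solution of \eqref{HJ} with initial datum $p\cdot x$ is
$p\cdot x+\e u_p(t/\e,x/\e)$. We say that \eqref{HJ} {\em homogenizes} if there is a
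continuous function $\ol H$ such that, almost surely and for all $p$, this solution
converges to $p\cdot x-t\ol H(p)$ locally uniformly in $[0,\infty)\times\R^N$. It is
known that, in both classes of examples above, this implies convergence to the
solution of $\partial_tu+\ol H(Du)=0$ for all uniformly continuous initial data
\cite{DK}.

\subsection{Statement of the main results}

We begin with linear operators.

\begin{theorem}\label{thm:linear}
In the linear setting, there is a number $\lambda_*$ such that the following
properties hold almost surely:
\begin{enumerate}[(i)]
\item $\lambda_1'=\lambda_1''=\lambda_*$;
\item for every $\gamma>0$ there is a stationary function $\phi$, in
$W^{2,q}_{\rm loc}(\ol\Om)$ for all $q<\infty$, positive in $\Om$ and vanishing on
$\partial\Om$, such that
\[
|(L+\lambda_*)\phi|\leq\gamma\phi\ \text{ a.e.~in }\Om,\qquad
\log\phi(x)=o(|x|)\ \text{ in each }\Om^r;
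\]
\item if $\Om=\R^N$ then
\[
\lambda_*=\sup_\phi\,\essinf_{\R^N}\frac{-L\phi}\phi
=\inf_\phi\,\esssup_{\R^N}\frac{-L\phi}\phi,
\]
where $\phi$ ranges over the positive functions of $W^{2,N}_{\rm loc}(\R^N)$ with
$\log\phi=o(|x|)$.
\end{enumerate}
\end{theorem}

Thus the maximum principle holds if $\lambda_*>0$ and fails if $\lambda_*<0$. We
make no claim about the case $\lambda_*=0$. By (ii), an arbitrarily small uniform
change of $c$ produces an exact stationary principal eigenfunction. Counter-example
\ref{ce} shows that condition \eqref{geo} cannot be dropped.

The remaining statements concern the nonlinear setting. The first two require
neither convexity nor homogenization.

\begin{theorem}\label{thm:limits}
Almost surely, $H^+$ and $H^-$ coincide on $\R^N$ with deterministic continuous
functions, and for all $p$
\begin{align*}
H^+(p)&=\limsup_{\delta\to0}\big(-\delta v_p^\delta(0)\big)
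=\limsup_{t\to\infty}\frac{-u_p(t,0)}t,\\
H^-(p)&=\liminf_{\delta\to0}\big(-\delta v_p^\delta(0)\big)
=\liminf_{t\to\infty}\frac{-u_p(t,0)}t.
\end{align*}
\end{theorem}

From now on $H^\pm$ denote these deterministic functions.

\begin{theorem}\label{thm:corr}
For every $p\in\R^N$ and $\gamma>0$ there is a stationary function $w$ such that,
almost surely, $w(x)=o(|x|)$ and
\[
H^-(p)-\gamma\leq F_p[w]\leq H^+(p)+\gamma\quad\text{in }\R^N.
\]
It is Lipschitz, with a deterministic constant which is independent of $\gamma$ and
locally bounded in $p$.
\end{theorem}

\begin{corollary}\label{cor:equiv}
The following properties are equivalent:
\begin{enumerate}[(i)]
\item equation \eqref{HJ} homogenizes;
\item $H^+\equiv H^-$;
\item for every $p$ there is a number $\ol H(p)$ such that, for every $\gamma>0$,
some stationary Lipschitz function $w$ satisfies
$\ol H(p)-\gamma\leq F_p[w]\leq\ol H(p)+\gamma$ in $\R^N$ almost surely.
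\end{enumerate}
In that case $\ol H=H^+=H^-$.
\end{corollary}

So approximate correctors exist whenever homogenization holds, for every slope and
on the original probability space, and the perturbed test function method \cite{Ev}
always applies. Definition \ref{def:H} then gives two variational formulas for
$\ol H$.

Although $H^+$ and $H^-$ may differ, their level sets are closely related. We write
$\conv$ for the convex hull.

\begin{theorem}\label{thm:hull}
Let $\mathcal B\subset\R^N$ be a closed ball and $\mu\in\R$.
\begin{enumerate}[(i)]
\item If $H^+<\mu$ on $\partial\mathcal B$, then
$\mathcal B\cap\{H^+>\mu\}\subset\conv\big(\mathcal B\cap\{H^-\geq\mu\}\big)$.
\item If $H^->\mu$ on $\partial\mathcal B$, then
$\mathcal B\cap\{H^-<\mu\}\subset\conv\big(\mathcal B\cap\{H^+\leq\mu\}\big)$.
\end{enumerate}
\end{theorem}

This leads to our main result. We call the medium {\em isotropic} if, for every
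rotation $O$, the random field $\big(O^TA(Ox)O,\,H(Oq,Ox)\big)$ has the same law as
$\big(A(x),H(q,x)\big)$. Individual realizations need not have any symmetry.

\begin{theorem}\label{thm:main}
Let $H$ be coercive. Then $H^+\equiv H^-$, and hence \eqref{HJ} homogenizes, in each
of the following cases:
\begin{enumerate}[1)]
\item $N\geq2$ and the medium is isotropic;
\item $N=1$;
\item the sublevel sets of $H^+$ are convex.
\end{enumerate}
\end{theorem}

To our knowledge, case 1 is new even for the equation
\[
\partial_tu-\e\Delta u+(|Du|^2-1)^2+V(x/\e,\om)=0,
\]
with $V$ bounded, Lipschitz and isotropic. The examples of \cite{Zi,FS,FFZ} show
that isotropy cannot simply be removed. Case 2 allows a degenerate diffusion and a
non-convex Hamiltonian at the same time. Case 3 applies when $H$ is convex in $q$,
because convex combinations of Lipschitz subsolutions are then subsolutions. It
gives a proof of the classical theorem which uses neither the subadditive ergodic
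theorem nor a control formula. We do not settle the case of anisotropic media with a
finite range of dependence.

\section{Preliminary considerations}

\subsection{Stationary functions}

We use the ergodic theorem in the following form \cite[Chapter 7]{JKO}. If $f$ is
bounded and stationary for a measure preserving action, then almost surely
$f(R\,\cdot)$ converges weakly-$*$ in $L^\infty(\R^N)$, as $R\to\infty$, to the
conditional expectation of $f(0)$ given the invariant events. The next two lemmas
are well known in substance (see, e.g., \cite{AS}).

\begin{lemma}\label{lem:slope}
Let the action be measure preserving, not necessarily ergodic. Let $\psi$ be
Lipschitz in $x$ with a deterministic constant, and suppose that
$\psi(\cdot+y)-\psi$ is stationary for each $y$. Then there is a bounded invariant
random vector $q$ such that
\[
\psi(x)=q\cdot x+o(|x|)\ \text{ almost surely},\qquad
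\EE[\psi(x)-\psi(0)]=\EE[q]\cdot x.
\]
If $\psi$ itself is stationary, then $q=0$.
\end{lemma}

\begin{proof}
By the ergodic theorem, $D\psi(R\,\cdot)$ converges weakly to an invariant vector
$q$. Hence the equi-Lipschitz functions $(\psi(Rx)-\psi(0))/R$ converge locally
uniformly to $q\cdot x$. The function $\EE[\psi(x)-\psi(0)]$ is additive and
continuous, so it is linear, and dominated convergence identifies it. If $\psi$ is
stationary, then $\psi(Rx)/R\to0$ in probability, and so $q=0$.
\end{proof}

In particular, let $S$ be a stationary random set which is nonempty with positive
probability. By ergodicity it is almost surely nonempty, and the lemma gives
\begin{equation}\label{dense}
\dist(x,S)=o(|x|)\quad\text{almost surely.}
\end{equation}

\begin{lemma}\label{lem:unif}
In the nonlinear setting, let $(f_t)_{t\geq1}$ be uniformly bounded stationary
functions, continuous in $\om$, such that $f_t$ is $(\ell/t)$-Lipschitz in $x$. Then
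there is a constant $m$ such that, almost surely,
\[
\forall R\geq0,\qquad\limsup_{t\to\infty}\,\sup_{|x|\leq Rt}f_t(x)=m.
\]
\end{lemma}

\begin{proof}
The variable $\limsup_tf_t(0)$ is invariant, so it is almost surely a constant $m$.
Given $\eta>0$, the set $S:=\{x:f_t(x)\leq m+\eta\text{ for all }t\geq j\}$ contains
$0$ with positive probability if $j$ is large. For $t\geq j$ we have
$f_t(x)\leq m+\eta+\ell\dist(x,S)/t$. We conclude by \eqref{dense}.
\end{proof}

\subsection{Known properties of $\lambda_1'$ and $\lambda_1''$}

The following facts are Theorems 1.6 and 1.7 and Propositions 2.1, 2.3 and 5.2 of
\cite{BR}, in the numbering of the arXiv version.

\begin{proposition}[\cite{BR}]\label{pro:BR}
Let $\Om$ be $\R^N$ or uniformly of class $C^{2,1}$, and let $L$ be uniformly
elliptic with bounded coefficients and continuous $a_{ij}$. Then:
\begin{enumerate}[(i)]
\item $-\sup c\leq\lambda_1''\leq\lambda_1'<+\infty$;
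\item if $\lambda_1''>0$, every $u\in W^{2,N}_{\rm loc}(\Om)$ which is bounded above,
satisfies $Lu\geq0$ and has $\limsup u\leq0$ at each point of $\partial\Om$, is
nonpositive;
\item $\lambda_1''$ is unchanged if the condition $\inf_\Om\phi>0$ is weakened to
$\inf_{\Om^r}\phi>0$ for all $r>0$;
\item $\lambda_1''$ is unchanged if one requires
$\phi\in W^{2,q}_{\rm loc}(\ol\Om)$ for all $q<\infty$.
\end{enumerate}
\end{proposition}

\subsection{Viscosity solutions}\label{sec:visc}

We use the stability of viscosity solutions and three further standard facts
\cite{CIL}.

{\em Perturbation.} Let $w$ be Lipschitz with $F_p[w]\leq f$, and let $\chi\in C^2$
satisfy $|D\chi|\leq\eta$ and $|D^2\chi|\leq\eta$ (operator norm). Then
\begin{equation}\label{pert}
F_p[w+\chi]\leq f+\varpi(\eta).
\end{equation}
Here $\varpi(\eta)\to0$ as $\eta\to0$, and $\varpi$ depends only on $A$, $H$ and on
bounds for $|p|$ and $|Dw|$. The corresponding inequality holds for supersolutions.
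Taking $\chi=\mp\eta\jp x$, we see that the values in Definition \ref{def:H} satisfy
\begin{equation}\label{sublin}
w\text{ Lipschitz},\ w=o(|x|):\qquad
F_p[w]\leq\mu\Rightarrow H^+(p)\leq\mu,\quad
F_p[w]\geq\mu\Rightarrow H^-(p)\geq\mu.
\end{equation}

{\em Comparison.} Let $u,v$ be Lipschitz. If $F_p[u]\leq\mu$ and $F_p[v]\geq\mu'$ in
an open set, with $\mu<\mu'$, then $u-v$ has no local maximum there. Next, let $g$ be
Lipschitz with $\essinf g'>0$. If $u$ is a subsolution and $v$ a supersolution of
$g(w)+F_p[w]=f$ in $\R^N$, with $f$ Lipschitz and $\sup(u-v)<\infty$, then $u\leq v$.
The same holds for the Cauchy problem in $[0,T]\times\R^N$.

It follows that $v_p^\delta$ and $u_p(t,\cdot)$ are unique, hence stationary and
continuous in $\om$. Moreover, if $M\geq\sup_\om|H(p,\om)|$,
\begin{equation}\label{bounds}
|\delta v_p^\delta|,\ \frac{|u_p|}t\leq M,\qquad
|\delta v^\delta_p-\delta v^\delta_{p'}|,\ \frac{|u_p-u_{p'}|}t\leq\varpi(|p-p'|).
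\end{equation}

{\em Symmetry.} Replacing $H(q,x)$ with $-H(-q,x)$ preserves all hypotheses except
coercivity, and replaces $H^\pm(p)$ with $-H^\mp(-p)$. Coercivity is used only in
Section \ref{sec:main}.

\section{Equality of $\lambda_1'$ and $\lambda_1''$}

\subsection{Proof of Theorem \ref{thm:linear}}

Fix $r_0>0$ so small that $\Om^{r_0}\neq\emptyset$ and that, for $r\leq r_0$, any
$x,y\in\Om^r$ are joined in $\Om^{r/2}$ by a curve of length at most $3d_\Om(x,y)$.
Such curves are obtained by pushing almost minimizing curves inward along the
normals. We call a family of stationary continuous functions $\psi$ on $\Om$
{\em tame} if
\[
\forall r\leq r_0,\ \forall x,y\in\Om^r,\qquad
|\psi(x)-\psi(y)|\leq C_r(1+d_\Om(x,y)),
\]
with deterministic constants $C_r$ common to the family. Suppose that $u$ ranges
over positive stationary solutions of equations $(L+V)u=0$, with the potentials $V$
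uniformly bounded in each $\Om^r$. Then the functions $\log u$ form a tame family, by
the Krylov-Safonov Harnack inequality.

\begin{lemma}\label{lem:ext}
To each member $\psi$ of a tame family one can associate a stationary function $\Psi$
on $\R^N$ with the following properties. The functions $\Psi$ have a common
deterministic Lipschitz constant. Almost surely, for each $r>0$, the quantity
$\sup_\psi\sup_{\Om^r\cap B_R}|\psi-\Psi|$ is finite and is $o(R)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{geo}, for $M$ large the stationary set
\[
S:=\{y\in\Om^{r_0}:\ d_\Om(y,z)\leq(\kappa+1)|y-z|+M\ \text{ for all }z\in\Om\}
\]
is nonempty with positive probability. On $S$ we have
$|\psi(y)-\psi(z)|\leq C'|y-z|+C''$, with constants independent of $\psi$. Therefore
$\Psi(x):=\inf_{y\in S}(\psi(y)+C'|x-y|)$ is finite, stationary and $C'$-Lipschitz,
and $|\psi-\Psi|\leq C''$ on $S$. For $x\in\Om^r\cap B_R$ and $r\leq r_0$,
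\eqref{dense} provides $y\in S$ with $|x-y|=o(R)$, uniformly in $x$. Then
$d_\Om(x,y)=o(R)$ by \eqref{geo}, and
\[
|\psi(x)-\Psi(x)|\leq C_r(1+d_\Om(x,y))+C''+C'|x-y|=o(R).\qedhere
\]
\end{proof}

For $k>\sup c$ and $f$ bounded, let $\cR_kf$ be the bounded solution of $(k-L)v=f$ in
$\Om$, $v=0$ on $\partial\Om$. It exists, as a limit of solutions in bounded domains,
and depends measurably on the data. By Proposition \ref{pro:BR} (i), (ii), it is
unique and nondecreasing in $f$. By uniqueness, $\cR_k$ preserves stationarity.

\begin{proof}[Proof of Theorem \ref{thm:linear}]
{\em Step 1: a logistic equation with a source.}
For $\lambda\in\R$ and $\delta\in[0,1]$ consider
\begin{equation}\label{logistic}
(L+\lambda)u=u^2-\delta\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om.
\end{equation}
A large constant $U$ is a supersolution. Take $k>\sup c$ with $k+\lambda\geq2U$, and
iterate the map $u\mapsto\cR_k((k+\lambda)u-u^2+\delta)$ starting from $U$. The
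iterates decrease to a stationary solution $u_\delta\geq0$. This solution lies above
every subsolution with values in $[0,U]$ which vanishes on $\partial\Om$.
Consequently $u_\delta\searrow u_0$ as $\delta\searrow0$.

If $\lambda>\lambda_1'$, a small multiple of an admissible function for $\lambda_1'$
is a subsolution of \eqref{logistic}, so that $u_0>0$. Conversely, if
$u_0\not\equiv0$ then $u_0>0$ by the strong maximum principle, and so
$\lambda\geq\lambda_1'$. Thus $\lambda_1'$ is measurable. Being invariant under
translations, it is almost surely equal to a constant $\lambda_*$.

{\em Step 2: a subexponential supersolution.}
Let $\lambda<\lambda_*$, so that $u_0\equiv0$. We have $(k-L)u_\delta\geq\delta$.
Comparison with a multiple of $r^2-|x-x_0|^2$ in $B_r(x_0)\subset\Om$ gives
$u_\delta\geq c_r\delta$ in $\Om^r$, with $c_r>0$. Hence the potential
$\lambda-u_\delta+\delta/u_\delta$ is bounded in $\Om^r$ independently of $\delta$,
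and the functions $\psi_j:=\log u_{1/j}$ form a tame family. Let $\Psi_j$ be given by
Lemma \ref{lem:ext}. The operator
\[
Q[\psi]:=e^{-\psi}Le^\psi
=a_{ij}\partial_{ij}\psi+a_{ij}\partial_i\psi\,\partial_j\psi+b_i\partial_i\psi+c
\]
is convex in $\psi$, and $Q[\psi_j]\leq-\lambda+u_{1/j}$.

We now take a weak limit, as in \cite{LS10}. The functions $\Psi_j-\Psi_j(0)$ are
bounded in $L^2(\PP\otimes e^{-|x|}dx)$ and have mean zero by Lemma \ref{lem:slope}.
By Mazur's lemma, there are finite convex combinations
$\sum_{j\geq n}t_{nj}(\Psi_j-\Psi_j(0))$, with deterministic weights, which converge
strongly. They are equi-Lipschitz, so a subsequence converges locally uniformly,
almost surely. The limit $\Psi$ has stationary increments and mean zero. By Lemma
\ref{lem:slope} and ergodicity, $\Psi=o(|x|)$.

Fix a typical $\om$. The functions $\psi_j-\Psi_j(0)$ are locally bounded in $\Om$,
uniformly in $j$. By interior estimates for their exponentials, they are bounded in
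$W^{2,q}_{\rm loc}(\Om)$ for all $q<\infty$. So a further subsequence of
$\sum_{j\geq n}t_{nj}(\psi_j-\Psi_j(0))$ converges weakly in these spaces, and in
$C^1_{\rm loc}(\Om)$, to a function $\chi$. The convexity of $Q$, the convergence
$u_{1/n}\to0$ and Lemma \ref{lem:ext} give
\[
Q[\chi]\leq-\lambda\ \text{ a.e.~in }\Om,\qquad\chi=o(|x|)\ \text{ in each }\Om^r.
\]

{\em Step 3: proof of (i).}
Let $C:=\sup Q[\jp x]$ and $\eta\in(0,1)$. The function $(1-\eta)\chi+\eta\jp x$ is
bounded below in each $\Om^r$, and by convexity
\[
Q[(1-\eta)\chi+\eta\jp x]\leq-(1-\eta)\lambda+\eta C.
\]
Proposition \ref{pro:BR} (iii) yields $\lambda_1''\geq(1-\eta)\lambda-\eta C$. Letting
$\eta\to0$ and $\lambda\to\lambda_*$, we obtain $\lambda_1''\geq\lambda_1'$. The
opposite inequality is Proposition \ref{pro:BR} (i).

{\em Step 4: proof of (ii).}
We may assume $\lambda_*=0$. Let $\theta(s):=\gamma\min(s-1,1)$ for $s\geq0$. Step 1
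with $\lambda=\gamma/2$ provides, after multiplication by a constant, a stationary
function $0<\phi_0\leq1/2$ which vanishes on $\partial\Om$ and satisfies
$L\phi_0\geq-\frac\gamma2\phi_0\geq\theta(\phi_0)\phi_0$. By (i) and Proposition
\ref{pro:BR} (iv), almost surely there is $\Phi\geq2$, locally bounded in $\ol\Om$,
with $L\Phi\leq\gamma\Phi=\theta(\Phi)\Phi$. It need not be stationary or measurable
in $\om$. Take $k>\max(3\gamma,\sup c)$ and set
\[
\phi_{n+1}:=\cR_k\big(k\phi_n-\theta(\phi_n)\phi_n\big).
\]
Each $\phi_n$ is bounded and stationary. The map $s\mapsto ks-\theta(s)s$ is
increasing, so the maximum principle for $L-k$ gives
$\phi_n\leq\phi_{n+1}\leq\Phi$. By estimates up to the boundary, the limit $\phi$ is a
stationary solution of $L\phi=\theta(\phi)\phi$ vanishing on $\partial\Om$. Since
$|\theta|\leq\gamma$, the function $\log\phi$ is tame. Lemmas \ref{lem:ext} and
\ref{lem:slope} show that it is $o(|x|)$ in each $\Om^r$.

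{\em Step 5: proof of (iii).}
By (ii), the supremum is at least $\lambda_*$ and the infimum is at most $\lambda_*$.
The argument of step 3 shows that the supremum is at most $\lambda_1''$. Finally,
suppose that $Q[\chi]\geq-\lambda$ with $\chi=o(|x|)$. Then $(1+\eta)\chi-\eta\jp x$ is
bounded above, and convexity gives
$Q[(1+\eta)\chi-\eta\jp x]\geq-(1+\eta)\lambda-\eta C$. Hence
$\lambda_1'\leq\lambda$.
\end{proof}

\subsection{The role of the geometric condition}

The conjecture fails for general deterministic operators \cite{MT}. Without
\eqref{geo} it also fails in stationary media, because the only road to infinity may
run through more and more exceptional regions.

\begin{counter}\label{ce}
There is a planar medium which satisfies all the hypotheses of the linear setting
except \eqref{geo}, and for which $\lambda_1''\leq-1$ and $\lambda_1'\geq0$ almost
surely.
\end{counter}

\begin{proof}
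The uniform spanning tree of $\Z^2$ is stationary, ergodic and has one end
\cite{Pe}. Orient its edges toward that end. Let $\Om$ consist of corridors of
half-width $1/8$ around the edges, smoothed by a fixed rule within distance $1/4$ of
the vertices, so that $\Om$ contains the $1/10$-neighborhood of the tree. A uniform
shift in $[0,1)^2$ makes the medium constructed below stationary and ergodic under
$\R^2$.

Let $v_0=0,v_1,v_2,\dots$ be the oriented ray from the origin. Let $D(v)<\infty$ be the
number of vertices whose ray contains $v$, and let
$\tau(m):=\min\{n:D(v_n)\geq m\}$. Then $\tau(m)\leq m$ and $\tau(m)\to\infty$. Choose
an increasing sequence of integers $m_j$ with
$\PP(\tau(m_{j+1})<jm_j)\leq2^{-j}$, and set $n_j:=\tau(m_j)$. Almost surely
$n_{j+1}/n_j\to\infty$. Let $E$ be the union of the unit squares centered at the
vertices $v$ such that $m_j\leq D(v)<m_{j+1}$ for some even $j$. For
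$n_j\leq n<n_{j+1}$, the vertex $v_n$ belongs to $E$ if and only if $j$ is even.

Fix a smooth nondecreasing function $\zeta$, equal to $0$ for $t\leq1/3$ and to $1$ for
$t\geq2/3$. For an edge $e$ with longitudinal coordinate $t\in[0,1]$, let $\zeta_e$ be
the function on $\Om$ equal to $\zeta(t)$ in the middle third of the corridor, to $0$
on its bounded side, and to $1$ on its unbounded side. The sum
$h:=\sum_e(\zeta_e-\zeta_e(v_0))$ is locally finite, has a stationary gradient, and
equals $n$ near $v_n$. For constants $\beta,k$ to be chosen, the operator
\[
L\phi:=e^{-\beta h}(\Delta-k^2\mathbf 1_E)(e^{\beta h}\phi)
\]
has bounded stationary coefficients.

Suppose that $\lambda_1''>-1$. Then some $\psi\geq e^{\beta h}$ satisfies
$\Delta\psi\leq(k^2\mathbf 1_E+1)\psi$. Let $I_n$ be its minimum on
$\ol B_{1/16}(v_n)$. Comparison in the $1/10$-neighborhood of the edge
$[v_n,v_{n+1}]$ gives $I_{n+1}\leq C_kI_n$. If $v_n,v_{n+1}\notin E$, it gives
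$I_{n+1}\leq C_0I_n$ with an absolute constant $C_0\geq1$. For $j$ odd and
$n=n_{j+1}-1$ we get $e^{\beta n}\leq C_k^{n_j}C_0^nI_0$. We fix $\beta>\log C_0$, and
this is impossible for large $j$.

Suppose that $\lambda_1'<0$. Then some $0<\psi\leq e^{\beta h}$ vanishing on
$\partial\Om$ satisfies $\Delta\psi\geq k^2\mathbf 1_E\psi$. Take $j$ even and
$n=n_{j+1}-1$. Let $s$ be the sum of the $\zeta_e$ over the edges between $v_{n_j}$ and
$v_n$. Its gradient is supported in $E$. We can therefore fix $k$, depending only on
$\beta$ and $\zeta$, so that $\Delta e^{2\beta s}\leq k^2\mathbf 1_Ee^{2\beta s}$. The
section $t=2/3$ of the last of these edges cuts off a bounded part of $\Om$ containing
$v_0$. On this section $h=n$ and $s=n-n_j$. The maximum principle gives
$\psi(v_0)\leq e^{\beta n-2\beta(n-n_j)}$. The right-hand side tends to $0$ as
$j\to\infty$, a contradiction.
\end{proof}

\section{Properties of $H^\pm$ and existence of approximate correctors}

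\subsection{Identification of the upper and lower limits}

The main point is that subsolutions given on larger and larger balls can be glued
into a single subsolution, at an arbitrarily small cost.

\begin{proof}[Proof of Theorem \ref{thm:limits}]
By symmetry it suffices to treat $H^+$. We apply Lemma \ref{lem:unif} for rational
$p$ and use \eqref{bounds}. This gives deterministic continuous functions $m_1,m_2$
such that, almost surely, for all $p\in\R^N$ and $R\geq0$,
\begin{equation}\label{m12}
\limsup_{\delta\to0}\sup_{|x|\leq R/\delta}\big(-\delta v_p^\delta(x)\big)=m_1(p),
\qquad
\limsup_{t\to\infty}\sup_{|x|\leq Rt}\frac{-u_p(t,x)}t=m_2(p).
\end{equation}
Fix such an $\om$, a slope $p$ and a number $M>0$ as in \eqref{bounds}. We drop $p$
from $v^\delta_p$, $u_p$, $m_1$, $m_2$ and prove that
$m_2\leq H^+(p)\leq m_1\leq m_2$.

{\em Step 1: $m_2\leq H^+(p)$.}
Let $w\leq0$ be Lipschitz with $F_p[w]\leq\mu$. By comparison
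$w(x)-\mu t\leq u(t,x)$, and so $m_2\leq\mu$.

{\em Step 2: $H^+(p)\leq m_1$.}
Let $\eta\in(0,1)$, $r_k:=2^k$ and $\delta_k:=4M/(\eta r_k)$, so that
$|v^{\delta_k}|\leq\eta r_k/4$. Define
\[
W_k(x):=v^{\delta_k}(x)-\eta\Big(r_k+\frac{|x|^2}{r_k}\Big),\qquad|x|\leq2r_k.
\]
The product $r_k\delta_k$ is constant. So, by \eqref{m12} and \eqref{pert}, there is
$k_0$ such that
\[
\forall k\geq k_0,\qquad F_p[W_k]\leq m_1+\eta+\varpi(4\eta)\quad\text{in }B_{2r_k}.
\]
On the sphere $|x|=2r_k$ we have
\[
W_k\leq-\tfrac{19}4\eta r_k<-\tfrac92\eta r_k\leq W_{k+1}.
\]
Moreover $W_k\leq-\frac34\eta r_k$, which tends to $-\infty$. Consider
\[
W(x):=\max\{W_k(x):\ k\geq k_0,\ |x|\leq2r_k\}.
\]
By the two preceding facts, near each point $W$ is the maximum of finitely many $W_k$
which are defined in a full neighborhood of that point. Hence $W$ is negative,
$(\ell+4\eta)$-Lipschitz, and satisfies $F_p[W]\leq m_1+\eta+\varpi(4\eta)$ in $\R^N$.
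We let $\eta\to0$.

{\em Step 3: $m_1\leq m_2$.}
Let $\eta\in(0,1)$ and let $x_\delta$ be a minimum point of $v^\delta(x)+\eta|x|$. Then
\begin{equation}\label{touch}
|x_\delta|\leq\frac{2M}{\eta\delta},\qquad v^\delta(x_\delta)\leq v^\delta(0),\qquad
v^\delta(x)\geq v^\delta(x_\delta)-\eta|x-x_\delta|\quad\text{for all }x.
\end{equation}
Set $\mu:=-\delta v^\delta(x_\delta)$ and $T:=\eta/(\delta\ell)$. We have
$F_p[v^\delta]\geq\mu-\delta\ell|x-x_\delta|$. By \eqref{pert}, the function
\[
v^\delta(x)-v^\delta(x_\delta)+\eta\Big(1+\frac tT\Big)\jp{x-x_\delta}
-\big(\mu-\varpi(2\eta)\big)t
\]
is a supersolution of $\partial_tu+F_p[u]=0$ for $0<t<T$. It is bounded below, and it is
nonnegative at $t=0$ by \eqref{touch}. It therefore lies above $u$. At the point
$(T,x_\delta)$ this gives
\[
-\delta v^\delta(0)\leq\mu\leq\frac{-u(T,x_\delta)}T+\frac{2\eta}T+\varpi(2\eta).
\]
Since $|x_\delta|\leq2M\ell\eta^{-2}T$, we can let $\delta\to0$ and use \eqref{m12}. We
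obtain $m_1\leq m_2+\varpi(2\eta)$, and we let $\eta\to0$.
\end{proof}

\subsection{Construction of the correctors}

The function $W$ above depends on the choice of an origin. We use it only as a
barrier for an equation whose solution is unique, and therefore stationary.

\begin{lemma}\label{lem:g}
Let $M\geq\max(1,|p|,\sup_\om|H(p,\om)|)$ and let $\ell$ be given by {\rm(L)} with
$R=M$. Let $g:\R\to\R$ be Lipschitz, with $\delta_0\leq g'\leq1/\ell$ a.e.~for some
$\delta_0>0$. Then the equation $g(w)+F_p[w]=0$ has a unique bounded Lipschitz solution
in $\R^N$. It is $\ell$-Lipschitz, stationary and continuous in $\om$.
\end{lemma}

\begin{proof}
Adding a constant to $w$, we may suppose that $g(0)=0$. Let $\pi$ be the projection of
$\R$ onto $I:=g^{-1}([-M,M])$, and set $e(s):=g(\pi s)-\delta_0\pi s$. The function $e$
is nondecreasing and $(1/\ell)$-Lipschitz, and $|e|\leq M$. The $\ell$-Lipschitz
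functions bounded by $2M/\delta_0$ form a convex set, which is compact for locally
uniform convergence. By (L), the map sending $w$ to the solution of
$\delta_0v+F_p[v]=-e(w)$ preserves this set. It is continuous by stability and
uniqueness. The Schauder-Tychonoff theorem then provides a solution of
$\delta_0w+e(w)+F_p[w]=0$. Comparison with the endpoints of $I$ shows that $w$ takes its
values in $I$, where $\delta_0s+e(s)=g(s)$. Uniqueness follows from comparison, and it
implies the last two properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Set $\mu_\pm:=H^\pm(p)\pm\gamma$. Theorem \ref{thm:limits} shows that $\mu_-<\mu_+$.
With $\ell$ as in Lemma \ref{lem:g}, choose $s_0>0$ and a nondecreasing
$(2\ell)^{-1}$-Lipschitz function $\theta$ such that
\[
\theta=-\mu_+\ \text{ on }(-\infty,-s_0],\qquad\theta=-\mu_-\ \text{ on }[s_0,+\infty).
\]
For $0<\delta,\delta'\leq(2\ell)^{-1}$, the lemma gives a stationary $\ell$-Lipschitz
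solution $w_{\delta,\delta'}$ of
\begin{equation}\label{pen}
\theta(w)+\delta\max(w,0)+\delta'\min(w,0)+F_p[w]=0.
\end{equation}
By Theorem \ref{thm:limits} and Definition \ref{def:H}, almost surely there are
Lipschitz functions $\underline W\leq-s_0$ and $\ol W\geq s_0$ with
$F_p[\underline W]\leq\mu_+$ and $F_p[\ol W]\geq\mu_-$. They are a subsolution and a
supersolution of \eqref{pen}, for all $\delta,\delta'$. Hence
\[
\underline W\leq w_{\delta,\delta'}\leq\ol W.
\]
Again by comparison, $w_{\delta,\delta'}$ is nonincreasing in $\delta$ and nondecreasing
in $\delta'$. So the limit $w:=\lim_{\delta'\to0}\lim_{\delta\to0}w_{\delta,\delta'}$
exists locally uniformly, almost surely. It is stationary and $\ell$-Lipschitz, and it
solves $F_p[w]=-\theta(w)$. The right-hand side lies in $[\mu_-,\mu_+]$. Finally,
$w=o(|x|)$ by Lemma \ref{lem:slope}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
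If (i) holds, then $-u_p(t,0)/t\to\ol H(p)$, and Theorem \ref{thm:limits} gives (ii).
Suppose that (ii) holds and set $\ol H:=H^\pm$. By \eqref{m12} and its symmetric
counterpart, $\e u_p(t/\e,x/\e)\to-t\ol H(p)$ locally uniformly in $(0,\infty)\times\R^N$.
The bound $|u_p|\leq Mt$ extends this up to $t=0$, which proves (i). Theorem
\ref{thm:corr} shows that (ii) implies (iii). Conversely, the functions $w$ in (iii) have
deterministic Lipschitz constants by ergodicity, so they are $o(|x|)$ by Lemma
\ref{lem:slope}. Then \eqref{sublin} gives $H^+(p)\leq\ol H(p)\leq H^-(p)$.
\end{proof}

\section{Relations between $H^+$ and $H^-$}

\subsection{Proof of Theorem \ref{thm:hull}}

We first describe the argument. If $H^+(p)>\mu$, there are supersolutions at level
$\mu$ on arbitrarily large balls which are almost touched from below by a plane of slope
$p$. We look at them from a random point and pass to the limit in law, a device used for
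correctors in \cite{CS}. This expresses their macroscopic gradients as averages of slopes
$q$ with $H^-(q)\geq\mu$. The difficulty is to keep these slopes inside $\mathcal B$. For
this we compare the supersolution with its inf-convolution by a cone. Wherever the two are
far apart, the supersolution is touched from below, on a large scale, with a slope in
$\partial\mathcal B$. The correctors of Theorem \ref{thm:corr} show that this is rare.

\begin{proof}[Proof of Theorem \ref{thm:hull}]
By symmetry it suffices to prove (i). After a translation in the gradient variable, we
may assume that $\mathcal B=\ol B_r(0)$. Let $p\in\mathcal B$ satisfy $H^+(p)>\mu$, so that
$|p|<r$. Choose $\gamma>0$ such that
\[
H^+(p)>\mu+\gamma,\qquad H^+\leq\mu-3\gamma\ \text{ on }\partial\mathcal B.
\]
The set $K:=\conv(\mathcal B\cap\{H^-\geq\mu\})$ is compact. Given $\eta\in(0,r-|p|)$, we
show that $K\neq\emptyset$ and $\dist(p,K)\leq\eta$. Let $\ell$ be a Lipschitz constant for
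the $v_p^\delta$ and for the correctors of Theorem \ref{thm:corr} with slopes in
$\mathcal B$.

{\em Step 1: a stationary length scale.}
Fix $\rho>0$ with $\varpi(\rho)\leq\gamma$, and set $\vartheta:=\min(1,\rho/(2r))$. Choose
$q_1,\dots,q_J\in\partial\mathcal B$ such that every point of $\partial\mathcal B$ is within
distance $\rho/4$ of one of them. Theorem \ref{thm:corr} provides stationary functions
$w_j=o(|x|)$ with $F_{q_j}[w_j]\leq\mu-2\gamma$. Define
\[
s_*(x):=\sup\Big\{s\geq0:\ \tfrac12\rho\vartheta s\leq\rho+
\max_j\osc_{\ol B_{2s}(x)}w_j\Big\}.
\]
This function is stationary and almost surely finite.

We now fix $\om$ for which these properties and Theorem \ref{thm:limits} hold. We also
require the conclusion of the ergodic theorem at $\om$ for a countable dense subset of
$C(\cE)$ and for the indicators of the events $\{s_*(0)>k\}$, $k\in\mathbb N$.

Take $\delta_n\to0$ with $-\delta_nv_p^{\delta_n}(0)\geq\mu+\gamma$. Let $x_n$ be a minimum
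point of $v_p^{\delta_n}(x)+\eta|x|$, and set
\[
z_n(x):=p\cdot(x-x_n)+v_p^{\delta_n}(x)-v_p^{\delta_n}(x_n).
\]
This function is Lipschitz with constant $\Lambda:=r+\ell$. By \eqref{touch}, the sequence
$(\delta_nx_n)$ is bounded, and
\begin{equation}\label{zn}
\begin{gathered}
z_n(x_n)=0,\qquad z_n(x)\geq p\cdot(x-x_n)-\eta|x-x_n|\quad\text{for all }x,\\
F[z_n]=-\delta_nv_p^{\delta_n}\geq\mu\quad\text{in }U_n:=B_{\gamma/(\ell\delta_n)}(x_n).
\end{gathered}
\end{equation}

{\em Step 2: comparison with the inf-convolution.}
Let
\[
Z_n(x):=\min_{y\in\R^N}\big(z_n(y)+r|x-y|\big).
\]
The minimum is attained because $r>|p|+\eta$, and $Z_n$ is $r$-Lipschitz. We claim that
there is $\tau\in(0,\gamma/\ell)$, independent of $n$, such that
\begin{equation}\label{close}
0\leq z_n(x)-Z_n(x)\leq\Lambda s_*(x)\quad\text{for }|x-x_n|\leq\tau/\delta_n.
\end{equation}

Let $y$ realize the minimum at $x$ and put $s:=|x-y|$. It suffices to show that
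$s\leq s_*(x)$, and we may assume $s>0$. From $z_n(y)+rs\leq z_n(x)$ and \eqref{zn} we get
\[
(r-|p|-\eta)\,s\leq(\Lambda+r)|x-x_n|.
\]
We can thus choose $\tau$ so small that $\ol B_{2s}(x)\subset U_n$ whenever
$|x-x_n|\leq\tau/\delta_n$.

Let $q:=r(x-y)/s\in\partial\mathcal B$. For every $y'$, the inequality
$\sqrt{1+t}\leq1+t/2$ gives
\[
r|x-y'|\leq rs-q\cdot(y'-y)+\frac r{2s}|y'-y|^2.
\]
The minimality of $y$ then implies
\begin{equation}\label{below}
z_n(y')-z_n(y)\geq q\cdot(y'-y)-\frac r{2s}|y'-y|^2.
\end{equation}
Choose $j$ with $|q-q_j|\leq\rho/4$, and consider
\[
\Theta(y'):=q_j\cdot y'+w_j(y')-\rho\jp{y'-y}.
\]
By \eqref{pert}, $F[\Theta]\leq\mu-\gamma$. Therefore $\Theta-z_n$ has no local maximum in
$U_n$. Its maximum over $\ol B_{\vartheta s}(y)\subset\ol B_{2s}(x)$ is then attained at a
point $y'$ with $|y'-y|=\vartheta s$. At this point
\[
z_n(y')-z_n(y)\leq\Theta(y')-\Theta(y)
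\leq q_j\cdot(y'-y)+\osc_{\ol B_{2s}(x)}w_j-\rho(\vartheta s-1).
\]
Combining this with \eqref{below}, we find
\[
\rho\vartheta s-\rho-\osc_{\ol B_{2s}(x)}w_j
\leq|q-q_j|\,\vartheta s+\tfrac12r\vartheta^2s\leq\tfrac12\rho\vartheta s.
\]
Hence $s\leq s_*(x)$, and \eqref{close} is proved.

{\em Step 3: the limit in law.}
Along a subsequence, $\delta_nx_n$ converges, and the functions
$\delta_nz_n(x_n+\cdot/\delta_n)$ converge locally uniformly to a Lipschitz function $V$. We
claim that the average of $DV$ over any ball $G\subset B_\tau(0)$ belongs to $K$.

Let $X_n$ be a uniformly distributed point of $G_n:=x_n+\delta_n^{-1}G$. Let $\mathbb Q_n$ be
the law of
\[
\Big(T_{X_n}\om,\ \ z_n(X_n+\cdot)-z_n(X_n),\ \ (z_n-Z_n)(X_n+\cdot)\Big)
\]
on $\cE\times C(\R^N)\times C(\R^N)$, with the topology of locally uniform convergence. We
denote the points of this space by $(\om',\zeta,Y)$.

The indicators of the sets $\delta_nG_n$ converge in $L^1$. By the choice of $\om$, the first
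marginal of $\mathbb Q_n$ therefore converges to $\PP$, and the probability that
$s_*(X_n)>k$ converges to $\PP(s_*(0)>k)$. Together with \eqref{close} and the uniform
Lipschitz bounds, this shows that $(\mathbb Q_n)$ is tight. Let $\mathbb Q$ be a limit point.
Since the radii of the $G_n$ diverge, $\mathbb Q$ is invariant under the continuous action
\[
(\om',\zeta,Y)\longmapsto\big(T_y\om',\ \zeta(y+\cdot)-\zeta(y),\ Y(y+\cdot)\big),
\qquad y\in\R^N.
\]
The distance from $G_n$ to $\partial U_n$ also diverges. By stability, $\mathbb Q$-almost
surely,
\[
F[\zeta]\geq\mu\ \text{ in $\R^N$, in the medium }\om',\qquad
\zeta-Y\ \text{ is $r$-Lipschitz}.
\]

We apply Lemma \ref{lem:slope} to $\mathbb Q$. There is a random vector $\xi$ such that
$\zeta(x)=\xi\cdot x+o(|x|)$. Since $Y$ is stationary, $Y(x)=o(|x|)$. It follows that
$|\xi|\leq r$. Moreover $\om'$ has law $\PP$, so the conclusion of Theorem \ref{thm:limits}
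holds at $\om'$ for all slopes simultaneously. Then \eqref{sublin}, applied to
$\zeta(x)-\xi\cdot x$, gives $H^-(\xi)\geq\mu$. Thus $\xi\in K$ almost surely. In particular
$K\neq\emptyset$ and $\EE_{\mathbb Q}[\xi]\in K$. Finally, for $e\in\R^N$,
\[
\EE_{\mathbb Q}[\xi]\cdot e=\EE_{\mathbb Q}[\zeta(e)]
=\lim_n\frac1{|G_n|}\int_{G_n}\big(z_n(x+e)-z_n(x)\big)\,dx
=\frac1{|G|}\int_GDV\cdot e.
\]
This proves the claim.

{\em Step 4: conclusion.}
By step 3, $DV\in K$ a.e.~in $B_\tau(0)$. Since $V(0)=0$, this and \eqref{zn} give
\[
p\cdot x-\eta|x|\leq V(x)\leq\max_{q\in K}q\cdot x\qquad\text{for }|x|<\tau.
\]
As $K$ is compact and convex, it follows that $\dist(p,K)\leq\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We know that $H^-\leq H^+$. By Corollary \ref{cor:equiv}, it suffices to prove the reverse
inequality. Taking $w\equiv0$ in Definition \ref{def:H}, we see that
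$H^-(q)\geq\inf_\om H(q,\om)$, and so $H^-(q)\to+\infty$ as $|q|\to\infty$.

Case 3) Let $\mu>H^-(p)$. Theorem \ref{thm:hull} (ii), applied to a large ball, gives
$p\in\conv\{H^+\leq\mu\}=\{H^+\leq\mu\}$. We let $\mu\searrow H^-(p)$.

For the other two cases, suppose by contradiction that
\[
H^-(p)<\mu_1<\mu_1'<\mu_2'<\mu_2<H^+(p)
\]
for some $p$ and some numbers $\mu_i,\mu_i'$. The set
$\mathcal U:=\{H^-<\mu_1'\}\cap\{H^+>\mu_2'\}$ is open, bounded and contains $p$. Its closure
is disjoint from both
\[
K_1:=\{H^+\leq\mu_1\}\qquad\text{and}\qquad K_2:=\{H^-\geq\mu_2\}.
\]
At each point of $\partial\mathcal U$, at least one of the following holds:
\[
\text{(a)}\quad H^-=\mu_1'>\mu_1,\qquad\qquad\text{(b)}\quad H^+=\mu_2'<\mu_2.
\]

Case 1) Rotating the medium rotates the argument $p$ in Definition \ref{def:H}. Since $H^\pm$
are deterministic, isotropy implies that they are radial. Let $r>|p|$ be the first radius at
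which the sphere $|q|=r$ is not contained in $\mathcal U$, and let $\mathcal B:=\ol B_r(0)$.
The shell $|p|\leq|q|\leq r$ lies in $\ol{\mathcal U}$. Consequently
\[
\conv(\mathcal B\cap K_i)\subset\{q:\ |q|<|p|\},\qquad i=1,2,
\]
and neither hull contains $p$. By radial symmetry, either (a) or (b) holds on the whole of
$\partial\mathcal B$. In the first case, Theorem \ref{thm:hull} (ii) with $\mu=\mu_1$ gives
$p\in\conv(\mathcal B\cap K_1)$. In the second, Theorem \ref{thm:hull} (i) with $\mu=\mu_2$
gives $p\in\conv(\mathcal B\cap K_2)$. Both are contradictions.

Case 2) Let $(\alpha,\beta)$ be the component of $\mathcal U$ containing $p$. Suppose that (a)
holds at $\beta$. Choose $\alpha'<\alpha$ with $H^-(\alpha')>\mu_1$. Theorem \ref{thm:hull} (ii)
gives
\[
p\in\conv([\alpha',\beta]\cap K_1)\subset(-\infty,\alpha),
\]
which is false. In the same way, (a) cannot hold at $\alpha$. Hence (b) holds at both endpoints.
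Theorem \ref{thm:hull} (i) then gives $p\in\conv([\alpha,\beta]\cap K_2)=\emptyset$, again a
contradiction.
\end{proof}

\end{document}
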